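# Optimal drawings of graphs of bounded cutwidth and the crossing numbers of periodic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every crossing-minimal drawing of a graph of bounded cutwidth has a planarization of bounded treewidth. It follows that the crossing number can be computed exactly in polynomial time on graphs of bounded cutwidth. These include graphs of bounded bandwidth and bounded-degree graphs of bounded pathwidth. It also follows that the crossing numbers of every periodic family satisfy $c_{n+p}=c_n+q$ for all $n\ge n_0$, with $p,q,n_0$ computable. This proves the conjecture of Dvořák and Mohar that limit crossing numbers are rational with computably bounded denominator.

## 1. Introduction

A drawing of a graph $G$ is *optimal* if it has the minimum possible number $\operatorname{cr}(G)$ of crossings. Its *planarization* is the plane graph obtained by making every crossing a vertex. A graph has *cutwidth* at most $w$ if its vertices can be ordered so that at most $w$ edges pass over each gap between consecutive vertices.

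A *tile* $T$ is a graph with two vertex sequences $a_1,\dots,a_k$ and $b_1,\dots,b_k$. The periodic graph $\odot(T^n)$ consists of $n$ cyclically arranged copies of the tile, with an edge from each $b_i$ to the vertex $a_i$ of the next copy. Put $c_n(T)=\operatorname{cr}(\odot(T^n))$.

### Previous results

Pinontoan and Richter [14] proved that $c(T)=\lim c_n(T)/n$ exists for connected tiles. Dvořák and Mohar [4] extended this to all tiles. Answering a question of Richter, they showed that $c(T)$ can be approximated to any precision. They conjectured that $c(T)$ is rational, with denominator bounded by a computable function of $T$ [4, Conjecture 1].

Computing the crossing number is NP-hard [7], even for cubic graphs (Hliněný [10]) and even for graphs of pathwidth 12 (Hliněný and Khazaliya [11]). Exact polynomial algorithms are known for bounded crossing number [9], for bounded vertex cover number [12], and for maximal graphs of pathwidth 3 [1]. To our knowledge, none was known for bounded cutwidth or bandwidth. Eppstein [5] showed that a graph of bounded cutwidth has *some* planarization of bounded width, but his drawings need not be optimal.

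### New results

**Theorem 1.** *There is a computable function $\Phi$ such that the planarization of every optimal drawing of a graph of cutwidth at most $w$ has treewidth at most $\Phi(w)$.*

**Theorem 2.** *For every fixed $w$, the crossing number of a graph of cutwidth at most $w$ can be computed in polynomial time.*

Graphs of bounded pathwidth and bounded degree have bounded cutwidth. By [10, 11], neither of these two restrictions suffices alone, unless P = NP.

**Theorem 3.** *Given a tile $T$, one can compute integers $p\ge1$, $q\ge0$ and $n_0$ such that $c_{n+p}(T)=c_n(T)+q$ for all $n\ge n_0$. In particular $c(T)=q/p$, and the conjecture of Dvořák and Mohar holds.*

Thus a finite computation gives an exact formula for the crossing numbers of an entire periodic family. Examples are the products $H\,\square\,C_n$ for fixed $H$, the generalized Petersen graphs $GP(n,k)$ for fixed $k$, and circulants with fixed jumps.

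### Outline

We map the faces of an optimal drawing to a tree and let $R$ be the largest diameter of a fibre. The aim is to bound $R$.

Sections 3–5 show that $G$ has a cut of bounded size near every sufficiently long path of the tree, where the required length is $O(R)$. Such cuts yield bipartitions of $G$ whose sides cross $O(R)$ times. Section 6 improves this bound to $O(R^{1-\gamma})$. Section 7 shows that the improvement is impossible when $R$ is large.

The idea of cutting a drawing and reconnecting the pieces at bounded cost is used in [4, 14]. The tree is the layering partition (see [2]) of the dual graph. Section 6 is modelled on cone comparison arguments for minimal surfaces.

## 2. The geometry of an optimal drawing

In Sections 2–7, $G$ has vertex set $V$ and cutwidth at most $w$, $D$ is an optimal drawing of $G$ on the sphere, and $P$ is its planarization. Implied constants depend only on $w$ and on the constants fixed in the statement being proved. All are computable from these.

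In an optimal drawing, loops are uncrossed and distinct components do not cross. So we assume that $G$ is connected and loopless, with at least one edge. Subdivision preserves optimality and the cutwidth bound. So we also assume that **each edge has at most one crossing**. The maximum degree of $P$ is at most $\Delta=\max(2w,4)$.

For $X\subseteq V$, put $\bar X=V\setminus X$. Let $\delta(X)$ be the set of edges between $X$ and $\bar X$, and let $D[X]$ be the drawing of $G[X]$. For disjoint $X,Y$, let $\chi(X,Y)$ count the crossings between $D[X]$ and $D[Y]$. Put $\chi(X)=\chi(X,\bar X)$.

With respect to $X$, a vertex of $P$ is *black* if all edges of $G$ containing it belong to $G[X]$. It is *white* if they all belong to $G[\bar X]$, and *mixed* otherwise. No edge of $P$ joins a black vertex to a white one. There are at most $\chi(X)+3|\delta(X)|$ mixed vertices.

### Distances

For faces $f,g$ of $P$, let $d_X(f,g)$ be the least number of crossings with $D[X]$ of a curve from $f$ to $g$ that avoids the vertices of $P$. This is a pseudometric, monotone in $X$. The distance in the dual graph is $d=d_V$.

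For each $v\in V$ fix an incident face $f_v$. As an argument of $d_X$, the vertex $v$ stands for $f_v$. Any two faces touching the same edge of $G$ are at distance at most $2\Delta$. We use two elementary facts.

**(F1)** If $X\cap Y=\emptyset$ and $G[Y]$ contains a path from $u$ to $v$, then $d_X(u,v)\le\chi(X,Y)$.

**(F2)** For each integer $t$ with $0\le t<d_X(f,g)$, there is a cycle of $P$ contained in $D[X]$ that separates the faces $h$ with $d_X(f,h)\le t$ from those with $d_X(g,h)<d_X(f,g)-t$. These cycles can be chosen pairwise edge-disjoint.

For (F1), follow the path. For (F2), consider the edges between faces at $d_X$-distances $t$ and $t+1$ from $f$. They form an edge-disjoint union of cycles, one of which separates $f$ from $g$ by parity. A shortest curve from $f$, or from $g$, to one of the corresponding faces $h$ crosses none of these edges.

**Lemma 4 (redrawing).** *Partition $V$ into $B,X_1,\dots,X_m$, allowing empty parts. Let $F$ be the set of edges joining distinct parts. Choose faces $p_i,z_i$ for each $i$. Put $z(x)=z_i$ for $x\in X_i$, and $z(x)=f_x$ for $x\in B$. Then*
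$$
\sum_{i<j}\chi(X_i,X_j)+\sum_i\chi(X_i,B)\le
\sum_i\sum_{\substack{xy\in F\\x\in X_i}}d_{X_i}(x,p_i)
+\sum_{xy\in F}d_B(z(x),z(y))+|F|^2 .
$$

*Proof.* Take $D[X_i]$ on a separate sphere and remove a small open disk from $p_i$. For each edge of $F$ with an end $x\in X_i$, join $x$ to the boundary of this disk by a $d_{X_i}$-shortest curve. Insert the resulting disk drawing into $D[B]$, as a small disk inside $z_i$. Complete the edges of $F$ by $d_B$-shortest curves avoiding the inserted disks.

Remove self-crossings of the new edges by shortcuts. Whenever two new edges cross twice, exchange their portions between the two crossings. These operations reduce the number of crossings among the new edges and create no others. At the end, the new edges cross each other at most $|F|^2$ times. Compare the resulting drawing with the optimal drawing $D$. ∎

We call the edges of $F$ *connecting edges* and say that $X_i$ is *placed* at $z_i$. The first sum on the right is the *extraction cost*, and $d_B(z(x),z(y))$ is the *length* of $xy$. The case $m=1$ gives, for all faces $p,q$,
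$$
\chi(X)\le\sum_{\substack{xy\in\delta(X)\\x\in X}}\bigl(d_X(x,p)+d_{\bar X}(y,q)\bigr)+|\delta(X)|^2. \tag{1}
$$

### The tree

Fix a face $o$ and define a rooted tree $\mathcal T$ as follows. Its nodes of level $t$ are the components of the subgraph of the dual induced by $\{f:d(o,f)\ge t\}$. The parent of such a node is the node of level $t-1$ containing it. Let $\pi(f)$ be the node of level $d(o,f)$ containing $f$. The map $\pi$ is surjective, and adjacent faces have equal or adjacent images.

The set of faces forming a non-root node is connected in the dual. So is its complement, by following shortest paths to $o$. Thus each edge $e$ of $\mathcal T$ determines a cycle $\Gamma_e$ of $P$, which separates the faces mapped to the two components of $\mathcal T-e$. These cycles are pairwise edge-disjoint.

Let $R$ be the least integer $R\ge2$ such that $d(f,g)\le R$ whenever $\pi(f)=\pi(g)$.

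Extend $\pi$ to $V$ by $\pi(v)=\pi(f_v)$. Now subdivide every edge $2\Delta$ more times, and map the new vertices along the tree path between the images of its ends. We keep the same notation for the subdivided graph. This arranges that adjacent vertices have equal or adjacent images. Moreover, $\pi(v)$ is within $O(1)$ of the image of every face touching an edge at $v$.

By following shortest paths towards $o$ up to a common ancestor, we obtain for all faces or vertices $x,y$
$$
d(x,y)\le\operatorname{dist}_{\mathcal T}(\pi(x),\pi(y))+O(R). \tag{2}
$$
A vertex is *within $r$* of a node or subtree if its image is. An edge is within $r$ if both its ends are.

**Lemma 5.** *Suppose a path $\sigma$ of $\mathcal T$ lies in the image of a connected subgraph of $G[X]$ and in the image of a connected subgraph of $G[\bar X]$. Then its length is $O(\chi(X)+|\delta(X)|+1)$.*

*Proof.* For all but $O(1)$ edges $e$ of $\sigma$, each of the two subgraphs has vertices on both sides of $\Gamma_e$. Then both meet $\Gamma_e$, so $\Gamma_e$ contains a mixed vertex. Each vertex lies on at most $\Delta$ of these cycles. ∎

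**Lemma 6.** *For every $k$ there is $C$ with the following property. Let $L\ge R$, and suppose $\delta(X)$ has at most $k$ edges, all within $L$ of a node $a$. Delete from $\mathcal T$ the ball of radius $CL$ about $a$. For each remaining component, the vertices mapped to it lie all in $X$ or all in $\bar X$.*

*Proof.* By (1) and (2), $\chi(X)=O(L)$. Suppose $x\in X$ and $y\in\bar X$ map to the same component. Since $G$ is connected, there are paths in $G[X]$ and $G[\bar X]$ from $x$ and $y$ to ends of edges of $\delta(X)$. Their images share a path of length at least $(C-1)L$. For large $C$ this contradicts Lemma 5. ∎

## 3. Narrow sets

Let $\sigma$ be an oriented path of $\mathcal T$. A vertex $v$ *projects* to the node of $\sigma$ nearest to $\pi(v)$. Let $U^-(\sigma)$ and $U^+(\sigma)$ be the sets of vertices that project to the first and last node, respectively.

A *$\sigma$-cut* of $X\subseteq V$ is a partition of $X$ into a *minus side* containing $X\cap U^-(\sigma)$ and a *plus side* containing $X\cap U^+(\sigma)$. Its *edges* are the edges between the sides. A cut for a subpath of $\sigma$ is also a $\sigma$-cut.

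We say that $X$ *traverses* $\sigma$ if $G[X]$ has a path from $U^-(\sigma)$ to $U^+(\sigma)$. If it does not, then $X$ has a $\sigma$-cut with no edges.

**Definition.** Let $K$ be a positive integer. A set $X$ is *$K$-narrow* if, for every oriented path $\sigma$ of length $KR$, it has a $\sigma$-cut with at most $K$ edges, all within $KR$ of $\sigma$. We call such a cut a *narrow cut*.

A $K$-narrow set is $K'$-narrow for all $K'\ge K$. A set inducing no edges is $1$-narrow.

**Lemma 7.** *A disjoint union of $N$ sets that are $K$-narrow, with at most $s$ edges between distinct sets, is $\max(N,2s+1)K$-narrow.*

*Proof.* A path of length at least $(2s+1)KR$ has a subpath $\tau$ of length $KR$ such that no end of the $s$ edges projects to its interior. Each of these edges then has both ends in $U^-(\tau)$ or both in $U^+(\tau)$. Combine narrow $\tau$-cuts of the $N$ sets. ∎

## 4. Sets that traverse a common path

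The following lemma excludes, for example, a ladder with many consecutive rungs stretched along the same long path of $\mathcal T$.

**Lemma 8.** *For all $K,k\ge1$ there are $M$ and $C$ with the following property. Let $X_1,\dots,X_M$ be disjoint $K$-narrow sets with union $A$. Suppose $|\delta(A)|\le k$ and $|\delta(X_i)|\le k$ for all $i$. Then no path of length $CR$ is traversed by all the $X_i$.*

*Proof.* Put
$$
L=KR,\qquad m=16K+1,\qquad s=k+kmK,\qquad M=2s .
$$
Suppose all the $X_i$ traverse $\sigma$. We show that $\sigma$ has length $O(R)$.

Let $\mathcal S$ be the smallest subtree containing $\sigma$ and the images of all ends of edges in $\bigcup_i\delta(X_i)$. These images, the ends of $\sigma$, and the branch nodes of $\mathcal S$ divide $\mathcal S$ into $O(1)$ paths, called *segments*. No end of an edge in $\bigcup_i\delta(X_i)$ projects to the interior of a segment.

A segment of length at least $3L$ is *heavy* if at least $m$ of the $X_i$ traverse it, and *light* otherwise. It suffices to bound the length of a longest segment $\sigma_0\subseteq\sigma$. We may assume that its length is at least $3L$, so it is heavy.

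Let $\mathcal S_0$ be the maximal subtree of $\mathcal S$ that contains $\sigma_0$ and no edge of a light segment. Delete from $\mathcal S_0$ the edges and interior nodes of its heavy segments. Call the remaining components *clusters*. Each cluster $\alpha$ has diameter $O(R)$. Choose a face $z_\alpha$ mapped to it.

**Step 1: a partition of $V$.** The parts will be a set $B$, a set $Q_\alpha$ for each cluster $\alpha$, and sets called *strands*. Put $\bar A$ into $B$. Assign each $v\in A$ according to the node $b$ of $\mathcal S$ nearest to $\pi(v)$. Each cut below is chosen once for each segment and each $X_i$.

1. If $b$ lies in a cluster $\alpha$, put $v$ into $Q_\alpha$.

2. Suppose $b$ is interior to a heavy segment $\tau$ of $\mathcal S_0$, oriented from $\alpha$ to $\beta$, and $v\in X_i$.
   - If $X_i$ does not traverse $\tau$, use an edgeless $\tau$-cut of $X_i$. Put $v$ into $Q_\alpha$ if it is on the minus side, and into $Q_\beta$ otherwise.
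   - If $X_i$ traverses $\tau$, use narrow cuts for the first $L$ and the last $L$ edges of $\tau$. Put $v$ into $Q_\alpha$ if it is on the minus side of the first cut. Put it into $Q_\beta$ if it is on the plus side of the last cut. The remaining vertices of $X_i$ form a *strand on $\tau$*.

3. If $b\notin\mathcal S_0$, the path from $\mathcal S_0$ to $b$ leaves a cluster $\alpha$ along a light segment $\tau$. Orient $\tau$ away from $\alpha$.
   - If no edge of $\delta(A)$ has its ends in $U^+(\tau)$, put $v$ into $Q_\alpha$.
   - Otherwise, use a narrow cut for the first $L$ edges of $\tau$ for each $X_i$ that traverses $\tau$, and an edgeless $\tau$-cut for every other $X_i$. Put $v$ into $Q_\alpha$ if it is on the minus side, and into $B$ otherwise.

The last case occurs for at most $k$ segments, and each contributes fewer than $mK$ cut edges. An edge joining distinct parts belongs to $\delta(A)$ or to one of the chosen cuts. Consequently these edges are as follows.

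- At most $s$ edges have an end in $B$. Each has its other end in some $Q_\alpha$ and is within $O(R)$ of $\alpha$.
- A strand on a segment from $\alpha$ to $\beta$ has at most $K$ edges to $Q_\alpha$, all within $O(R)$ of $\alpha$. The same holds with $\beta$ in place of $\alpha$.

For a strand $S$ on a segment $\tau$ from $\alpha$ to $\beta$, put
$$
h(S)=d_S(z_\alpha,z_\beta),\qquad \ell_\tau=d_B(z_\alpha,z_\beta).
$$
The strand contains a path from a vertex within $L$ of $\alpha$ to a vertex within $L$ of $\beta$. Hence (F1) and (2) give, for distinct strands $S,S'$ on $\tau$,
$$
\chi(S,S')\ge h(S)-O(R),\qquad \chi(S,B)\ge\ell_\tau-O(R). \tag{3}
$$

**Step 2: splitting and placing the strands.** Place $Q_\alpha$ at $z_\alpha$. Consider a strand $S$ on $\tau$ as above. Choose an integer $r_0=O(R)$ such that the ends of its edges to $Q_\alpha$ and $Q_\beta$ have $d$-distance at most $r_0$ from $z_\alpha$ and $z_\beta$, respectively.

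For each $t$ with $r_0\le t<\ell_\tau-r_0$, (F2) gives a cycle in $D[B]$ separating these two groups of ends.

- Suppose $D[S]$ crosses one of these cycles at most $K$ times. Choose the cycle $\Gamma$ that it crosses least often, say $\lambda_S$ times. Split $S$ according to the sides of $\Gamma$, and place the two halves at $z_\alpha$ and $z_\beta$, respectively.
- Otherwise, place all of $S$ at $z_\alpha$. Let $\lambda_S\le K$ be the number of its edges to $Q_\beta$.

In both cases, exactly $\lambda_S$ connecting edges incident with $S$ join parts placed at different clusters. Each of the edge-disjoint cycles is crossed at least $\lambda_S$ times. So the total length of these edges is
$$
\lambda_S\ell_\tau\le\chi(S,B)+O(R). \tag{4}
$$

The strand contains at most $4K$ ends $x$ of connecting edges, counted with multiplicity. Each satisfies $d_S(x,z_\alpha)\le h(S)+O(R)$. This is immediate for edges to $Q_\alpha$ and $Q_\beta$. For an edge crossing $\Gamma$, follow a $d_S$-shortest curve from $z_\alpha$ to $z_\beta$ until it reaches $\Gamma$. Then run alongside $\Gamma$ to that edge, crossing $D[S]$ at most $K$ more times.

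In Lemma 4, use $z_\alpha$ as the face $p_i$ for $Q_\alpha$ and for the parts of $S$. The total extraction cost is then at most
$$
4K\sum_S h(S)+O(R). \tag{5}
$$

**Step 3: improving the placement.** Form a multigraph $\Sigma$ whose vertices are the clusters and one vertex representing $B$. Its edges are the connecting edges between different vertices of $\Sigma$, except those that come from strands on $\sigma_0$. By (4), its total length is at most
$$
\sum_{S\text{ not on }\sigma_0}\chi(S,B)+O(R).
$$

Let $\alpha_0,\beta_0$ be the clusters at the ends of $\sigma_0$. Choose a set $W$ of clusters containing both, with the fewest edges of $\Sigma$ leaving it. At most $s$ edges leave $W$. By Menger's theorem, there are edge-disjoint paths starting in $\{\alpha_0,\beta_0\}$, one ending with each edge leaving $W$, and otherwise contained in $W$.

Move every part placed at a cluster of $W$ to $z_{\alpha_0}$. Edges inside $W$ now have length zero, including the edges omitted from $\Sigma$. An edge leaving $W$ has new length at most $\ell_{\sigma_0}$ plus the old length of its path. All other lengths are unchanged. So the total length of all connecting edges is now at most
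$$
s\ell_{\sigma_0}+\sum_{S\text{ not on }\sigma_0}\chi(S,B)+O(R). \tag{6}
$$

**Step 4: counting.** Let $\chi^*$ be the number of crossings between distinct parts of the partition from Step 1. By Lemma 4, $\chi^*$ is at most the sum of (5) and (6).

Each heavy segment of $\mathcal S_0$ has at least $16K+1$ strands, and $\sigma_0$ has $2s$ strands. Therefore (3) gives
$$
\chi^*\le\frac12\sum_{\{S,S'\}}\chi(S,S')+\frac12\sum_{S\text{ on }\sigma_0}\chi(S,B)+\sum_{S\text{ not on }\sigma_0}\chi(S,B)+O(R),
$$
where the first sum is over unordered pairs of distinct strands.

Each crossing counted by $\chi^*$ has weight at most $1$ on the right. It has weight at most $1/2$ if it involves a strand on $\sigma_0$. Hence $\chi(S)=O(R)$ for every strand $S$ on $\sigma_0$. Lemma 5, applied to paths in $S$ and in a second strand on $\sigma_0$, shows that $\sigma_0$ has length $O(R)$. ∎

## 5. The whole graph is narrow

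**Proposition 9.** *For all $j,k$ there is $K$ such that every $A\subseteq V$ with $|\delta(A)|\le k$ and with $G[A]$ of cutwidth at most $j$ is $K$-narrow. In particular, $V$ is $O(1)$-narrow.*

*Proof.* We use induction on $j$, for all $k$ simultaneously. The case $j=0$ is trivial. Let $j\ge1$, and fix an ordering of $A$ of width at most $j$.

**Blocks.** Call an interval of the ordering *full* if one component of the subgraph it induces has $j$ edges over a single gap. Scan $A$ from left to right, closing the current interval as soon as it is full. This partitions $A$ into *blocks* $A_1,\dots,A_n$, all full except possibly the last. Write $A_{<i}$ for the union of the blocks before $A_i$, and similarly for other ranges.

Every union of consecutive blocks has at most $k'=k+2j$ boundary edges. A block without its last vertex induces a graph whose components have cutwidth at most $j-1$. By induction and Lemma 7, all blocks are $O(1)$-narrow.

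By Lemma 8, there are $M=O(1)$ and $L_0=O(R)$ such that

$(*)$ among any $M$ consecutive blocks, at least one does not traverse a given path of length $L_0$.

For $i<n$, let $C_i$ be a component witnessing that $A_i$ is full. It contains all edges of $G[A]$ over some gap. Thus every path in $G[A]$ from $A_{<i}$ to $A_{>i}$ meets $C_i$.

Put $J_i=A_{i-M}\cup\dots\cup A_{i+M}$. Call $i$ *regular* if $M<i<n-M$ and $J_i$ contains no end of an edge of $\delta(A)$. All but $O(1)$ indices are regular.

**Claim.** *Let $a$ be a node and $r\ge R$ an integer. Suppose $i$ is regular and $A_i$ has a vertex $x$ within $r$ of $a$. Then one of the following holds, with constants independent of $r$.*

*(a) There is a set $Z_i$ with $A_{<i-M}\subseteq Z_i\subseteq A_{\le i+M}$ that is joined to $A\setminus Z_i$ by $O(1)$ edges, all within $O(r)$ of $a$.*

*(b) Every vertex of $G$ within $r$ of $a$ belongs to $J_i$.*

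*Proof of the claim.* By Lemma 7, $J_i$ is $K_1$-narrow for some $K_1=O(1)$. Put $L_1=K_1R$. Let $C$ be the constant of Lemma 6 for $K_1$ edges, and put $r_1=r+2CL_1+1$.

Let $Y$ be the set of ends in $J_i$ of the edges of $\delta(J_i)$. Call $y\in Y$ *far* if its distance from $a$ is at least $r_1+2L_1+L_0$. For each far $y$, take three consecutive subpaths $\tau_1,\tau_2,\tau_3$ of the path from $a$ to $\pi(y)$. They have lengths $L_1,L_0,L_1$, and $\tau_1$ starts at distance $r_1$ from $a$.

Let $F$ consist of the edges of a narrow $\tau_3$-cut of $J_i$ for each far $y$, together with the edges of $\delta(J_i)$ at the other vertices of $Y$. Suppose $F$ separates $A_{<i-M}$ from $A_{>i+M}$ in $G[A]$. Then (a) holds for the set of vertices reachable from $A_{<i-M}$ in $G[A]-F$.

Otherwise, take a shortest path between these two sets in $G[A]-F$. Its interior $\Pi$ lies in $J_i$ and starts at a far vertex $y$. Use the subpaths $\tau_1,\tau_2,\tau_3$ belonging to $y$. The path $\Pi$ stays on the plus side of the $\tau_3$-cut, so it lies in $U^+(\tau_2)$. It meets each of $C_{i-M},\dots,C_{i+M}$.

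By $(*)$, there are indices $i-M\le i'<i<i''\le i+M$ such that $A_{i'}$ and $A_{i''}$ do not traverse $\tau_2$. The connected graphs $C_{i'}$ and $C_{i''}$ meet $U^+(\tau_2)$, so they avoid $U^-(\tau_2)$. Hence they lie in $U^+(\tau_1)$.

Take a narrow $\tau_1$-cut of $J_i$. Let $X$ be the vertex set of the component of its minus side that contains $x$. Then $X$ avoids $C_{i'}$ and $C_{i''}$. Since $i$ is regular, every vertex of $Y$ has a neighbour in $A_{<i-M}\cup A_{>i+M}$. A path from $x$ to such a neighbour must meet $C_{i'}$ or $C_{i''}$, so $X\cap Y=\emptyset$.

Therefore $\delta(X)$ consists of edges of the $\tau_1$-cut. There are at most $K_1$ of them, all within $2L_1$ of the first node of $\tau_1$. The ball of radius $r$ about $a$ is connected and has distance more than $2CL_1$ from that node. It contains $\pi(x)$. By Lemma 6, every vertex mapped to this ball lies in $X$, which gives (b). This proves the claim.

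**Reducing to boundedly many blocks.** We will fix $r=O(R)$ below. Let $\sigma$ be a path with midpoint $a$ whose length is a sufficiently large constant multiple of $r$. Let $I$ be the set of indices of the blocks with a vertex within $r$ of $a$. We construct $\Lambda\subseteq A$ with the following properties.

1. $\Lambda$ is disjoint from $U^-(\sigma)\cup U^+(\sigma)$.
2. $\delta(\Lambda)$ has $O(1)$ edges, all within $O(r)$ of $a$.
3. The set $I'=\{i\in I:A_i\not\subseteq\Lambda\}$ has size at most a constant $N_0$ independent of $r$.

If (b) holds for some regular $i\in I$, then $|I|\le2M+1$ and we take $\Lambda=\emptyset$. So assume that (a) holds for all regular $i\in I$.

The regular indices form $O(1)$ maximal intervals. In each one, take a maximal family $i_1<\dots<i_t$ of members of $I$ with consecutive differences greater than $2M$. Then $Z_{i_1}\subseteq\dots\subseteq Z_{i_t}$.

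For $u<v$, the set $Z_{i_v}\setminus Z_{i_u}$ contains every block $A_i$ with $i_u+M<i<i_v-M$. It contains no end of an edge of $\delta(A)$. So its boundary has $O(1)$ edges, all within $O(r)$ of $a$. By Lemma 6 and the length of $\sigma$, it contains all or none of $U^-(\sigma)$, and all or none of $U^+(\sigma)$.

Hence at most two of the disjoint sets $Z_{i_{u+1}}\setminus Z_{i_u}$ meet $U^-(\sigma)\cup U^+(\sigma)$. Put all the others into $\Lambda$. Together they form at most three sets of the form $Z_{i_v}\setminus Z_{i_u}$. Every index of $I'$ in this interval is within $2M$ of $i_1$, of $i_t$, or of an index defining one of the two exceptional sets. Doing this for every interval gives properties 1–3.

**The cut.** By Lemma 7, $A'=\bigcup_{i\in I'}A_i$ is $K_2$-narrow, with $K_2$ independent of $r$. Also $|\delta(A')|\le N_0k'$. Now fix
$$
r=(2N_0k'+1)K_2R .
$$
Then $\sigma$ has a subpath $\tau$ of length $K_2R$, lying within $r$ of $a$, such that no end of an edge of $\delta(A')$ projects to its interior. Let $F'$ consist of $\delta(\Lambda)$ and the edges of a narrow $\tau$-cut of $A'$.

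Suppose $G[A]-F'$ has a path from $U^-(\sigma)$ to $U^+(\sigma)$. By property 1, it avoids $\Lambda$. It has a subpath whose ends map to the two ends of $\tau$ and whose other vertices project to the interior of $\tau$. The first vertex of this subpath is within $r$ of $a$ and outside $\Lambda$, so it lies in $A'$. No edge of the subpath belongs to $\delta(A')$. Hence the subpath lies in $A'$ and uses an edge of the $\tau$-cut, a contradiction.

So $A$ has a $\sigma$-cut whose edges lie in $F'$. These are $O(1)$ edges within $O(R)$ of $\sigma$, as required. ∎

## 6. Separating a black path from a white path

Put $\gamma=\frac13\log_2\frac{22}{21}>0$.

**Lemma 10.** *Fix $c$, and let $\Pi,\Pi'$ be paths in $P$. Call $X\subseteq V$ admissible if it makes all vertices of $\Pi$ black and all vertices of $\Pi'$ white. Suppose some admissible set $X_0$ has $|\delta(X_0)|\le c$ and $\chi(X_0)\le cR$. Then some admissible set has $O(R^{1-\gamma})$ mixed vertices.*

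*Proof.* We may assume that $R$ is large. Define
$$
\mu(\theta)=\min\{\chi(X)+\theta|\delta(X)| : X\text{ admissible}\}.
$$
Let $\theta$ be a power of two with $R^{2/3}\le\theta\le R$. Let $X$ attain the minimum, and put $k=|\delta(X)|$. Since $\mu(\theta)\le2cR$, we have $k\le2cR^{1/3}\le\theta$.

Choose faces $p$ and $q$ incident with $\Pi'$ and $\Pi$, respectively. The *depth* of $v\in\bar X$ is $d_X(p,v)$. The path $\Pi'$ is disjoint from $D[X]$, so every end of an edge meeting $\Pi'$ has depth at most $1$. Thus for each $t\ge1$ the set
$$
X_t=X\cup\{v\in\bar X : v\text{ has depth greater than }t\}
$$
is admissible.

Let $k_t$ count the edges of $\delta(X)$ whose end in $\bar X$ has depth greater than $t$. Let $b_t$ count the edges of $G[\bar X]$ whose ends have depths $t$ and $t+1$. Each edge counted by $b_t$ crosses $D[X]$. Put $s_t=\sum_{u\ge t}b_u$, so that $s_1\le\chi(X)$. We claim that
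$$
|\delta(X_t)|=k-k_t+b_t,\qquad \chi(X_t)\le\chi(X)-s_t .
$$

The equality holds because depth changes by at most one along an edge of $G[\bar X]$. For the inequality, the $s_t$ crossings just described are no longer counted. A newly counted crossing would involve two edges outside $G[X]$, one with an end of depth greater than $t$ and one with an end of depth at most $t$. Neither edge has another crossing. So these two ends could be joined without meeting $D[X]$, which is impossible.

Minimality of $X$ now gives $s_t+\theta k_t\le\theta b_t$ for all $t\ge1$. Hence $k_t\le b_t$ and $s_{t+1}\le(1-1/\theta)s_t$. It follows that
$$
\sum_{\substack{xy\in\delta(X)\\x\in X}}d_X(x,p)
\le2\Delta k+\sum_{t\ge0}k_t
\le(2\Delta+2\theta+1)k+s_{2\theta+1}
\le3\theta k+e^{-2}\chi(X).
$$
The same estimate holds for $\bar X$ and $q$, by symmetry. Inequality (1) therefore gives
$$
\chi(X)\le7\theta k+2e^{-2}\chi(X),
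$$
so $\chi(X)\le10\theta k$. Thus $\mu(\theta)\le11\theta k$, and
$$
\mu(\theta/2)\le\mu(\theta)-\theta k/2\le\tfrac{21}{22}\,\mu(\theta).
$$

There are $\frac13\log_2R-O(1)$ powers of two in $[R^{2/3},R]$. Since $\mu$ is nondecreasing, $\mu(1)=O(R^{1-\gamma})$. A set attaining $\mu(1)$ has at most $3\mu(1)$ mixed vertices. ∎

## 7. Proof of Theorem 1

**Proposition 11.** $R=O(1)$.

*Proof.* Suppose $R$ is large. Choose faces $f,g$ with $\pi(f)=\pi(g)=a$ and $d(f,g)=R$. The level of $a$ is at least $R/2$. Put $n=\lfloor R/10\rfloor$.

Call the cycles $\Gamma_e$, for the first $n$ edges $e$ on the path from $a$ to the root, *rows*. Call the cycles given by (F2) for $X=V$ and $t=n,\dots,2n-1$ *columns*. Each vertex of $P$ lies on at most $\Delta$ rows and at most $\Delta$ columns.

Shortest dual paths from $f$ and from $g$ to $o$ cross every row within their first $n$ steps. Thus every row has edges on both sides of every column, and so meets every column. Moreover, every edge of $G$ that meets a row is within $n+O(1)\le R$ of $a$.

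Order $V$ as $v_1,\dots,v_N$ with width at most $w$, and put $V_t=\{v_1,\dots,v_t\}$. By Proposition 9, $V$ is $K$-narrow with $K=O(1)$. We modify $V_t$ so that its boundary lies near $a$.

Consider an edge of $\delta(V_t)$ with an end $y$ at distance more than $(K+1)R$ from $a$. Let $\tau$ be the part of the path from $a$ to $\pi(y)$ between distances $R$ and $(K+1)R$. Add to $V_t$ the plus side of a narrow $\tau$-cut of $V$. This side contains both ends of the edge and no vertex within $R$ of $a$. Let $X_t$ be the result of doing this for all such edges.

The boundary $\delta(X_t)$ has $O(1)$ edges, all within $O(R)$ of $a$. So $\chi(X_t)=O(R)$ by (1). The sets $X_t$ and $V_t$ give the same colours to all vertices on rows.

For each $0\le t<N$, some row has only $O(1)$ vertices that are mixed for $X_t$ or for $X_{t+1}$. Deleting these leaves a path $\Pi_t$ in that row which meets $\Omega(R)$ columns. This path is monochromatic for both $X_t$ and $X_{t+1}$. It has the same colour for both, because moving the single vertex $v_{t+1}$ cannot turn a white vertex of $P$ black.

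The path $\Pi_0$ is white and $\Pi_{N-1}$ is black. So for some $t$, the set $X_t$ makes $\Pi_{t-1}$ white and $\Pi_t$ black. By Lemma 10, there is a set with the same property and only $O(R^{1-\gamma})$ mixed vertices.

For large $R$ we can therefore choose a column meeting $\Pi_{t-1}$, a column meeting $\Pi_t$, and a row, none of which has a mixed vertex. Their union is connected and contains both a white and a black vertex. This is a contradiction. ∎

*Proof of Theorem 1.* A planar graph with no $g\times g$ grid minor has treewidth at most $6g-5$ [15]. So it suffices to bound the grid minors of $P$.

Suppose $P$ has a $5g\times5g$ grid minor. The four sides of a central square of side length $g$ give four connected subgraphs of $P$. The grid has a unique embedding in the sphere. Hence opposite sides are separated by $g-1$ disjoint cycles of $P$, obtained from concentric rectangles around one of them.

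The faces incident with each side map onto a subtree of $\mathcal T$, and the subtrees of consecutive sides intersect. In a tree, this forces the subtrees of two opposite sides to intersect. So two faces with the same image are at distance at least $g-1$. Therefore $g\le R+1$, and Proposition 11 completes the proof. ∎

## 8. The algorithm

We use the composition theorem for monadic second-order (MSO) logic [3, 13]. Fix a quantifier rank and a bound on the number of labelled vertices. Then graphs have finitely many MSO types. The type of a graph obtained by disjoint union, by adding edges between labelled vertices, or by renaming or forgetting labels is computable from the types of the inputs. We fix a rank large enough to express planarity.

*Proof of Theorem 2.* We may assume that $G$ is connected and loopless, with $m$ edges. Obtain $H$ by subdividing each edge $m+1$ times. A *pairing* $\mathcal M$ is a family of disjoint pairs of subdivision vertices. Let $H/\mathcal M$ be obtained by identifying each pair.

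If $H/\mathcal M$ is planar, then $\operatorname{cr}(G)\le|\mathcal M|$. Conversely, any two edges cross at most once in an optimal drawing. So by Theorem 1 there is a pairing $\mathcal M^*$ of size $\operatorname{cr}(G)$ such that $H/\mathcal M^*$ is planar and has treewidth at most $t=\max(2,\Phi(w))$.

Put $k=\Delta(t+1)$, and call $X\subseteq V(H)$ *eligible* if $|\delta_H(X)|\le k$. Since $H$ is connected, a set is determined up to complementation by its boundary. So there are $O(|E(H)|^k)$ eligible sets, and they can be listed in polynomial time.

Take a rooted nice tree decomposition of $H/\mathcal M^*$ of width at most $t$, with empty root bag. The vertices forgotten below a node have all their other neighbours in its bag. Their preimage in $H$ is therefore eligible. Hence $V(H)$ can be built by binary disjoint unions from the pairs of $\mathcal M^*$ and the unpaired singletons, using only eligible sets.

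For an eligible set $X$ and a pairing $\mathcal M$ inside it, consider the type of $H[X]/\mathcal M$. The labelled vertices are the ends of the edges of $\delta_H(X)$, taken in a fixed order of $E(H)$. We keep a table of costs indexed by eligible sets and types.

- Initialize singletons with cost $0$ and identified pairs with cost $1$.
- Process the eligible sets $X$ in order of size. For each partition of $X$ into two nonempty eligible sets and each pair of their table entries, compute the combined type and add the costs. Keep the minimum for each type.

Return the least cost of an entry for $V(H)$ whose type is planar. Every entry is realized by a pairing, so the answer is at least $\operatorname{cr}(G)$. The decomposition for $\mathcal M^*$ shows that it is at most $\operatorname{cr}(G)$. For fixed $w$ the running time is polynomial. ∎

## 9. Periodic graphs

A subset of $\mathbb N^2$ is *linear* if it has the form $b+\mathbb Np_1+\dots+\mathbb Np_r$. It is *semilinear* if it is a finite union of linear sets. In this section MSO formulas may quantify over sets of vertices and sets of edges. We use two known theorems.

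- **Courcelle's semilinearity theorem** ([3, Chapter 7]; see also [6]). Given an MSO formula $\varphi(X,Y)$ and an integer $t$, consider all pairs $(|X|,|Y|)$ such that $\varphi(X,Y)$ holds in some graph of treewidth at most $t$. This set is semilinear, and a description of it is computable.
- **The Ginsburg–Spanier theorem** [8]. The semilinear sets are, effectively, exactly the sets definable in Presburger arithmetic.

We first prove a statement more general than Theorem 3 requires.

**Theorem 12.** *Let $\mathcal C$ be an MSO-definable class of simple graphs of cutwidth at most $w$. Whenever $\mathcal C$ has a member with $n$ vertices, let $\kappa(n)$ be the least crossing number of such a member. Then $\{(n,\kappa(n))\}$ is semilinear, and a description is computable from $w$ and the defining formula.*

*Proof.* Consider a graph $H$ with a vertex set $X$ and an edge set $Y$ satisfying the following conditions.

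- $H-Y$ is a subdivision of some $G\in\mathcal C$, with $X$ as its set of original vertices.
- $Y$ is a matching on $V(H)\setminus X$.
- Contracting $Y$ gives a planar graph.

These conditions are MSO-expressible. For the first, the edges of $G$ are the paths of $H-Y$ with both ends in $X$ and interior outside $X$. For the third, exclude $K_5$ and $K_{3,3}$ minors whose branch sets contain both ends or neither end of each edge of $Y$.

The conditions imply $\operatorname{cr}(G)\le|Y|$. By Theorem 1, every $G\in\mathcal C$ has such a representation with $|Y|=\operatorname{cr}(G)$ and with $H$ of treewidth at most $2\max(2,\Phi(w))+1$. Apply Courcelle's theorem with this bound. Taking the least second coordinate for each first coordinate is Presburger-definable. ∎

Suppose a function on the positive integers has a semilinear graph. Each of its linear sets lies on a non-vertical line, since otherwise it would contain two points with the same first coordinate. The projections of these linear sets to the first coordinate are ultimately periodic. Hence the function is *eventually quasi-linear*: beyond a threshold, it is affine on each residue class modulo some integer. The threshold, the modulus and the affine functions are computable.

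*Proof of Theorem 3.* Order the vertices of $\odot(T^n)$ copy by copy. This shows that its cutwidth is at most $|E(T)|+3k$, for all $n$.

We describe these graphs as covers. A *voltage assignment* gives each oriented edge an integer, with the opposite integer for the reverse orientation. The *lift to $\mathbb Z_n$* has vertices $(u,x)$ with $x\in\mathbb Z_n$. An edge from $u$ to $v$ with voltage $a$ joins $(u,x)$ to $(v,x+a)$.

In $\odot(T)$, give voltage $1$ to the added edges from $b_i$ to $a_i$, and voltage $0$ to all other edges. The lift to $\mathbb Z_n$ is $\odot(T^n)$. Subdivide each edge twice, keeping its voltage on one of the three pieces. This makes all the graphs simple and preserves crossing numbers and the cutwidth bound.

The crossing number is additive over components, so consider one component $Q$ of the base graph. By relabelling the fibres, we may assume that the voltages vanish on a spanning tree of $Q$. If all voltages vanish, the lift has crossing number $n\operatorname{cr}(Q)$.

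Otherwise, let $g$ be the greatest common divisor of the voltages, and let $\psi$ be the voltage assignment divided by $g$. Let $Q_m$ be the lift of $(Q,\psi)$ to $\mathbb Z_m$. It is connected. The original lift to $\mathbb Z_n$ consists of $\gcd(n,g)$ copies of $Q_{n/\gcd(n,g)}$. Its crossing number is therefore
$$
\gcd(n,g)\,\operatorname{cr}\bigl(Q_{n/\gcd(n,g)}\bigr). \tag{7}
$$
Taking $n=gm$ shows that the graphs $Q_m$ have bounded cutwidth.

We claim that $\{Q_m:m\ge1\}$ is MSO-definable. Fix a vertex $u$ of $Q$ and a closed walk $W$ at $u$ of total $\psi$-voltage $1$. For each oriented edge $e$ outside the spanning tree, let $W_e$ be its fundamental closed walk at $u$. Consider connected graphs with a covering map to $Q$ such that every lift of each walk $W_eW^{-\psi(e)}$ is closed. This is an MSO condition, because a covering map is a vertex labelling with local constraints and there are finitely many fixed walks.

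Each $Q_m$ satisfies the condition. Conversely, in any such cover the walks $W_e$ generate a transitive permutation group on the fibre of $u$, and $W_e$ acts as $W^{\psi(e)}$. So $W$ acts as a single cycle, of length $m$ say, and the cover is $Q_m$. This proves the claim.

The graph $Q_m$ has $m|V(Q)|$ vertices. By Theorem 12, $\operatorname{cr}(Q_m)$ is eventually quasi-linear in $m$. The same then holds for (7), and for the sum $c_n(T)$ over all components. All the data are computable.

Finally, $c_n(T)/n$ converges to $c(T)$ [4]. So all the affine functions have slope $c(T)$. If $p$ is the modulus, then $c_{n+p}(T)-c_n(T)=p\,c(T)$ for all $n$ beyond the computed threshold. Take $q=p\,c(T)$. ∎

## 10. Remaining questions

The exponent in Theorem 2 depends on $w$, and we have not tried to make the bounds practical. We do not know whether the crossing number is fixed-parameter tractable in the cutwidth. We also do not know whether Theorems 1 and 2 extend to bounded-degree graphs of bounded treewidth, since the induction in Proposition 9 relies on a linear ordering.
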